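\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\newtheorem{prop}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\un}{\mathbf{1}}
\newcommand{\eps}{\epsilon}

\title[The front of $X+Y\to 2X$ with two mobile species]{Large deviations and speed of the front in a one dimensional model of $X+Y\to 2X$ with two mobile species}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the reaction $X+Y\to 2X$ on the integer lattice when both species perform simple random walks, with arbitrary jump rates. For unequal rates this system has neither monotonicity nor sub-additivity. We prove that, at every density and for every ratio of the rates, the front obeys a full large deviations principle. The rate function is convex and vanishes exactly on $[0,v]$, where $v>0$ is the almost sure speed of the front. We also compute the speed at high density, and find that very mobile $Y$ particles reduce it by the factor $2/\pi$.
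\end{abstract}

\maketitle

\section{Introduction}

Particles of two types, $X$ and $Y$, perform independent continuous time symmetric simple random walks on $\Z$, with total jump rates $D_X>0$ and $D_Y\ge0$. A $Y$ particle which shares a site with an $X$ particle is at once converted into an $X$ particle. We fix the unit of time by setting $D_X=2$, and we write $D_Y=2D$. Initially the sites $x\ge1$ carry independent Poisson numbers of $Y$ particles with mean $\rho>0$, and each site $x\le0$ carries $\eta(x)$ particles of type $X$. The {\it front} $r_t$ is the largest site reached by an $X$ particle up to time $t$. The model describes an autocatalytic reaction, or the spread of an infection in a moving population. Physicists have studied it as an example where discreteness invalidates the mean field description \cite{MSB,Pan}. In that description the front is pulled, and its speed does not involve $D_Y$.

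Two cases are well understood. When $D_Y=0$, a shape theorem holds in every dimension \cite{AMP,RS}. In dimension one, Comets, Quastel and Ram\'irez \cite{CQR} proved a central limit theorem, and B\'erard and Ram\'irez \cite{BR10} proved a large deviations principle whose rate function vanishes exactly on $[0,v]$. Sharp slowdown estimates, in discrete time, are given in \cite{CKN}. When $D_X=D_Y$, Kesten and Sidoravicius proved a shape theorem \cite{KS05,KS08}, and a central limit theorem for the front is proved in \cite{BR16}. The latter paper also treats $D_X>D_Y$ for a modified, monotone, dynamics in which visited sites stay infectious.

For $D_X\ne D_Y>0$, the time at which a particle is converted affects its later trajectory, so that an additional $X$ particle can delay the front. Linear upper and lower bounds on the growth are due to Kesten and Sidoravicius \cite{KS05} and to Dauvergne and Sly \cite{DS}. The law of large numbers is stated as an open problem in \cite{BR10}. We know of no large deviations principle with mobile $Y$ particles, even for equal rates. Our main result provides one for all rates, under the following condition.

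\medskip
\noindent{\bf Assumption (H).} The variables $\eta(x)$, $x\le0$, are independent of each other and of the $Y$ particles, $\eta(0)\ge1$, and for some $\gamma>0$,
$$\sum_{x\le0}(1+|x|)^{-5/4}\log\E\, e^{\gamma\eta(x)}<+\infty .$$

This covers a single $X$ particle, any bounded deterministic configuration, and a Poisson configuration with a particle added at the origin.

\begin{theorem}\label{t:ldp}{\bf Large deviations principle.}
Let $\rho>0$ and $D\ge0$. There exist $v=v(\rho,D)\in(0,+\infty)$ and a convex function $I:[0,+\infty)\to[0,+\infty)$ such that, for every initial condition satisfying {\bf (H)}, $r_t/t\to v$ almost surely, and
\begin{align*}
\limsup_{t\to+\infty}\frac1t\log\P\Big[\frac{r_t}t\in C\Big]&\le-\inf_{C}I\qquad\text{for closed }C\subset[0,+\infty),\\
\liminf_{t\to+\infty}\frac1t\log\P\Big[\frac{r_t}t\in G\Big]&\ge-\inf_{G}I\qquad\text{for open }G\subset[0,+\infty).
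\end{align*}
The function $I$ vanishes on $[0,v]$, and is positive and strictly increasing on $(v,+\infty)$.
\end{theorem}

Our second result identifies the speed at high density. In contrast with the mean field prediction, it depends on the mobility of the $Y$ particles.

\begin{theorem}\label{t:speed}{\bf Speed at high density.}
\begin{itemize}
\item[(a)] For every fixed $D\ge0$, $\ \lim_{\rho\to+\infty}v(\rho,D)/\rho=1$.
\item[(b)] One has
$$\lim_{\rho\to+\infty}\liminf_{D\to+\infty}\frac{v(\rho,D)}\rho=\lim_{\rho\to+\infty}\limsup_{D\to+\infty}\frac{v(\rho,D)}\rho=\frac2\pi .$$
\end{itemize}
\end{theorem}

The constant has a simple explanation. Very mobile $Y$ particles reach the front as a steady stream, whose rate must be $\phi=\rho v$ by conservation of mass. A time $t$ after the front has entered a site, about $\phi t$ particles sit there. The front therefore waits for a mean time $\sqrt{\pi/(2\phi)}$, which gives $v=2\rho/\pi$. A slowdown for large $D_Y$ has been seen in simulations of a version with finite reaction rate \cite{MNL}.

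Our arguments are one dimensional, and do not give the shape theorem for unequal rates on $\Z^d$, $d\ge2$. They also use the Poisson law of the $Y$ particles, whereas \cite{BR10} has a fixed number of them per site and allows a faster growth of $\eta$.

In \cite{BR10}, the rate function exists by sub-additivity, and its positivity follows from a monotone coupling with biased walks. Neither tool is available here. To prove existence, we cut a fast trajectory into blocks. A pigeonhole argument over scales gives a block length for which, in most blocks, the rightmost $X$ particle does not retreat far behind its starting point. We show that such a block can be produced from a small finite configuration. We also show that this configuration can be rebuilt, at negligible cost, well ahead of all the other particles. Blocks can then be repeated at will.

The same rebuilding shows that, if $T(n)$ is the hitting time of $n$, then $\limsup T(n)/n$ is a constant which does not depend on the initial state. The covering argument of Katznelson and Weiss \cite{KW} turns this into the law of large numbers and, at the same time, into the exponential decay of all speedups. No renewal structure is needed. A different way around non-monotonicity, for finite range systems which dominate oriented percolation, is the shifted coupling of \cite{BCC}.

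The paper is organized as follows. Section~\ref{s:constr} constructs the process and collects its basic properties. Section~\ref{s:ldp} proves the existence of the rate function, and deduces Theorem~\ref{t:ldp} from the results of Section~\ref{s:up} on speedups and of Section~\ref{s:down} on slowdowns. Theorem~\ref{t:speed} is proved in Section~\ref{s:speed}. An appendix contains the estimates on hitting times.

\section{Construction and basic properties}\label{s:constr}

We denote by $S$ and $W$ random walks started at $0$ which jump to each neighbor at rate $1$ and at rate $D$ respectively, and by $P$, $E$ their law and expectation. With $\kappa(\theta):=2(\cosh\theta-1)$, the processes $e^{\theta S_t-\kappa(\theta)t}$ and $e^{\theta W_t-D\kappa(\theta)t}$ are martingales. We set $w(x):=(1+|x|)^{-5/4}$. The value of the constant $C$ may change from line to line.

\subsection{Construction of the process}

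A {\it state} is a pair $\xi=(\eta,u)$. Here $\eta$ is a configuration of $X$ particles on $\{x\le0\}$ with $\eta(0)\ge1$ and $\|\eta\|:=\sum_x\eta(x)w(x)<+\infty$, and the {\it profile} $u$ is a map from $\{1,2,\dots\}$ to $[0,1]$. One particle at the origin is {\it tagged}. The model of the introduction has $u\equiv1$, and {\bf (H)} implies $\|\eta\|<+\infty$ a.s.

Under $\P_\xi$, the $X$ particles follow independent copies of $S$. The $Y$ particles are the points $(\omega,S)$ of an independent Poisson process $\Pi$ with intensity
$$\sum_{y\ge1}\rho\, u(y)\,P(y+W\in\cdot)\otimes P(S\in\cdot).$$
Call {\it leader} the position $z_t$ of the rightmost $X$ particle. The particle $(\omega,S)$ follows $\omega$ up to the first time $\sigma$ such that $\omega_\sigma=z_\sigma$. It is then converted, and sits at $\omega_\sigma+S_{t-\sigma}$ at time $t\ge\sigma$. Thus all $Y$ particles are to the right of the leader. We let
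$$r_t:=\max_{s\le t}z_s,\qquad T(n):=\inf\{t\ge0;\ r_t\ge n\},\qquad \Delta_n:=T(n+1)-T(n).$$
In particular $T(n)=0$ for $n\le0$. Each $T(n)$ is finite, since the tagged particle is recurrent.

Let $\Pi_{n,t}$ be the set of points of $\Pi$ with $\min_{s\le t}\omega_s\le n$. Its cardinality is a Poisson variable, and
\begin{equation}\label{e:count}
\E_\xi|\Pi_{n,t}|\le\rho\Big(n+E\max_{s\le t}W_s\Big)\le\rho\big(n+\min(Dt,\sqrt{8Dt})\big).
\end{equation}
Only finitely many initial $X$ particles meet the tagged one before time $t$. Hence the process is well defined up to time $\sup_nT(n)$, which is infinite by \eqref{e:linear} below.

We often use the following observation. Declare some untagged initial $X$ particles to be {\it old}, and call {\it core} the process built without them from the same walks. Suppose that on $[0,t]$ the old particles stay at or below the leader of the core, or that they stay strictly below the leader of the full process. Then the two processes have the same leader and the same conversions on $[0,t]$.

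\subsection{The state seen from the leader}

Let $\sigma$ be a deterministic time or one of the times $T(m)$. Let $\F_\sigma$ be generated by $\sigma$ and by the trajectories of the $X$ particles up to time $\sigma$, each one taken from its conversion on. Let $\eta_\sigma$ be their configuration at time $\sigma$, shifted by $-z_\sigma$. For $y\ge0$, put
\begin{equation}\label{e:profile}
u_\sigma(y):=E\big[u(z_\sigma+y+W_\sigma);\ z_\sigma+y+W_s>z_{\sigma-s}\text{ for }0<s\le\sigma\big],
\end{equation}
where only $W$ is averaged. For $\sigma=T(m)$ we write $\F_m$ and $\xi_m=(\eta_m,u_m)$, and we call $m$ a {\it level}. Properties like the next one are used in \cite{BR16,Sly,DS}.

\begin{lemma}\label{l:poisson}
Given $\F_\sigma$, the process after time $\sigma$, shifted by $-z_\sigma$, has law $\P_{(\eta_\sigma,u_\sigma)}$. For $m\ge1$, define $\F_m^-$ like $\F_m$, but leaving out the particles converted at the instant $T(m)$. Given $\F_m^-$, their number is Poisson with mean $\rho u_m(0)$.
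\end{lemma}

\begin{proof}
Fix the walks of the initial $X$ particles. For a finite set $\pi$ of pairs $(\omega,S)$, run the dynamics with $\pi$ in place of $\Pi$. Let $A(\pi)$ be the set of all pairs whose path $\omega$ meets the resulting leader during $[0,\sigma]$. A subset $\pi$ of $\Pi$ is the set of particles converted by time $\sigma$ if and only if $\pi\subset A(\pi)$ and $(\Pi\setminus\pi)\cap A(\pi)=\emptyset$. By the multivariate Mecke formula \cite[Theorem 4.4]{LP}, given this subset, the rest of $\Pi$ is a Poisson process with the original intensity restricted to $A(\pi)^c$. Reversing time in $\omega$ gives \eqref{e:profile}, and the Markov property of the walks gives the first claim. For the second one, replace $[0,\sigma]$ by $[0,\sigma)$.
\end{proof}

Let $\Phi_t:=\sum e^{x}$, summed over the positions $x$ of the $X$ particles. By Lemma~\ref{l:poisson}, given $\F_t$, the mean number of $Y$ particles at $z_t+1$ is at most $\rho$. So $e^{-\beta t}\Phi_t$, stopped at any $T(n)$, is a supermartingale for $\beta:=\kappa(1)+\rho e+\rho D$, as in \cite{CQR}. Therefore $\sup_nT(n)=+\infty$ and
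\begin{equation}\label{e:linear}
\liminf_{n\to+\infty}T(n)/n\ge1/\beta\qquad\text{a.s.}
\end{equation}

\begin{lemma}\label{l:profile}
Assume that $1-u(y)\le Ae^{-\theta y}$ for all $y\ge1$. Then the following holds for $y\ge1$.
\begin{itemize}
\item[(i)] If $z_\sigma=r_\sigma$, then $u_\sigma(y)\ge e^{-2D\sigma}u(r_\sigma+y)$ and
$$1-u_\sigma(y)\le P\Big(\max_{s\le\sigma}W_s\ge y\Big)+Ae^{D\kappa(\theta)\sigma-\theta(r_\sigma+y)} .$$
The first term on the right is at most $e^{D\kappa(\theta)\sigma-\theta y}$.
\item[(ii)] If $A=1$, $D\kappa(\theta)\le\alpha\theta$, and $z_{\sigma-s}\le z_\sigma+k-\alpha s$ for $0\le s\le\sigma$, then $1-u_\sigma(y)\le e^{-\theta(y-k)}$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) follows from \eqref{e:profile} and $z_{\sigma-s}\le r_\sigma$. For (ii), let $\tau$ be the first $s$ at which the constraint in \eqref{e:profile} fails, or $\tau=\sigma$ if there is none. Since $z_0=0$,
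$$1-u_\sigma(y)\le Ee^{-\theta(z_\sigma+y+W_\tau-z_{\sigma-\tau})}\le e^{-\theta(y-k)}Ee^{-\theta W_\tau-\alpha\theta\tau},$$
and optional stopping concludes.
\end{proof}

\subsection{Changing the state}

The next lemma changes the profile, and the one after it rebuilds a given configuration of $X$ particles.

\begin{lemma}\label{l:change}
Let $N_y$ be the initial number of $Y$ particles at $y$. For all profiles $u,u'$ and every event $F$,
$$\P_{(\eta,u')}(F)\ge e^{-\rho\sum_y(1-u(y))}\,\E_{(\eta,u)}\Big[\un_F\prod_yu'(y)^{N_y}\Big].$$
\end{lemma}

\begin{proof}
Take a field with profile $u$ and keep each particle at $y$ with probability $u'(y)$. Add an independent field with profile $u'(1-u)$. The result has profile $u'$. Now restrict to the event that nothing has been removed or added.
\end{proof}

\begin{lemma}\label{l:reset}
Let $\zeta$ be a configuration of $k$ particles in $[-\ell,0]$ with $\zeta(0)\ge1$. Let $h\ge1$ and $0<\delta\le1$. Start from the tagged particle alone, with profile $u$. The event $\{z\ge0\text{ on }[0,\delta],\ z_\delta=r_\delta=h,\ \eta_\delta=\zeta\}$ has probability at least
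$$e^{-2-\rho(h+D)}\,\frac{(\delta/2)^h}{h!\,(k-1)!}\Big(\rho\,u(h)\,e^{-2D-2}\,\frac{(\delta/2)^\ell}{\ell!}\Big)^{k-1}.$$
\end{lemma}

\begin{proof}
Ask that the tagged particle make $h$ jumps to the right before time $\delta/2$, and no other jump before $\delta$. Ask that $\Pi_{h,\delta}$ consist of $k-1$ points, with $\omega\equiv h$ on $[0,\delta]$. Ask finally that their walks $S$ make, before time $\delta/2$, the numbers of jumps to the left prescribed by $\zeta$, and no other jump before $\delta$. The bound follows from \eqref{e:count}.
\end{proof}

\subsection{Good states}

For $M\ge1$, let
$$\G_M:=\{(\eta,u);\ \|\eta\|\le M,\ 1-u(y)\le e^{-y/M}\text{ for all }y\ge1\},\qquad\G:=\bigcup_M\G_M .$$
An initial law is {\it admissible} if $\eta$ satisfies {\bf (H)} and $u$ is deterministic, with $1-u(y)\le e^{-\theta y}$ for some $\theta>0$. Every fixed state in $\G$ is admissible.

We say that the level $m$ is {\it $K$-regular} if $T(m)-T(j)\le K(m-j)$ for all $0\le j\le m$. Proceeding from the right, one covers the other levels in $[0,n]$ by disjoint intervals $(j,m]$ with $T(m)-T(j)>K(m-j)$. Hence
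\begin{equation}\label{e:riesz}
\#\{0\le m\le n;\ m\text{ is not $K$-regular}\}\le T(n)/K .
\end{equation}

\begin{prop}\label{p:good}
Fix an admissible law and $c,\eps,A>0$. There exists $M$ such that, for all $n\ge1$,
$$\P\big(T(n)\le cn,\ \#\{0\le m<n;\ \xi_m\notin\G_M\}>\eps n\big)\le e^{-An}.$$
\end{prop}

\begin{proof}
Let $K:=2c/\eps$ and assume $T(n)\le cn$. By \eqref{e:riesz}, all but $\eps n/2$ levels are $K$-regular. At a regular level $m$ we have $z_{T(m)-s}\le m-s/K$. So Lemma~\ref{l:profile}(ii) gives $1-u_m(y)\le e^{-y/M}$ as soon as $M$ is large.

It remains to bound the sum of $\|\eta_m\|$ over the regular levels $m<n$. Attach to each particle the variable $R:=\sup_{s\ge0}(S_s-s/(2K))$, which has an exponential tail. Consider a particle converted while the front is at $j\le m$. At time $T(m)$, it is at distance at least $(m-j)/2-R$ behind $m$. Its total contribution to the sum is thus at most $2R+C$, and it belongs to $\Pi_{n,cn}$.

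Similarly, an initial particle started at $x$ is at distance at least $|x|+m/2-R$ behind $m$. Its total contribution is at most
$$U_x:=\lceil(2R-|x|)^+\rceil+C\min(1,nw(x)).$$
For small $s>0$ we have $Ee^{sU_x}\le\exp(Cs\min(1,nw(x)))$. Take $Cs\le\gamma$. Since $\log\E e^{a\gamma\eta(x)}\le a\log\E e^{\gamma\eta(x)}$ for $0\le a\le1$, {\bf (H)} and \eqref{e:count} show that the sum $\Sigma$ of all these bounds satisfies $\E e^{s\Sigma}\le e^{Cn}$. Thus $\P(\Sigma>\eps Mn/2)\le e^{-An}$ for large $M$, which concludes the proof.
\end{proof}

\section{Proof of the large deviations principle for $t^{-1}r_t$}\label{s:ldp}

\begin{prop}\label{p:J}
There exists a convex function $J:(0,+\infty)\to[0,+\infty)$ such that, for every admissible law and every $c>0$,
$$\lim_{n\to+\infty}n^{-1}\log\P(T(n)\le cn)=-J(c).$$
\end{prop}

This proposition is proved in the rest of this section. The next two are the main results of Sections~\ref{s:up} and~\ref{s:down}.

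\begin{prop}\label{p:up}
There exists $v\in(0,+\infty)$ such that, for every admissible law, $T(n)/n\to1/v$ a.s., and $\limsup_nn^{-1}\log\P(T(n)\le cn)<0$ for all $c<1/v$.
\end{prop}

\begin{prop}\label{p:down}
Let $0\le b<v$ and $b'>b$. For every admissible law, $\P(bt\le r_t\le b't)\ge\exp(-Ct^{2/3})$ for all large $t$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{t:ldp}]
The law of large numbers follows from Proposition~\ref{p:up}. That proposition also shows that $J$ is positive on $(0,1/v)$ and, being continuous, vanishes on $[1/v,+\infty)$. Put $I(b):=bJ(1/b)$ and $I(0):=0$. Then $I$ is convex, vanishes on $[0,v]$, and is positive, hence strictly increasing, on $(v,+\infty)$. Since $\{r_t\ge bt\}=\{T(\lceil bt\rceil)\le t\}$, Proposition~\ref{p:J} gives
$$\lim_{t\to+\infty}t^{-1}\log\P(r_t\ge bt)=-I(b).$$
Taking $b=\inf C$ gives the upper bound. If $v<b<b'$, then $I(b)<I(b')$, so that $t^{-1}\log\P(bt\le r_t<b't)\to-I(b)$. This gives the lower bound at the points of $G\cap(v,+\infty)$. If $G$ meets $[0,v]$, the lower bound follows from Proposition~\ref{p:down}.
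\end{proof}

\subsection{Extracting blocks from a fast trajectory}

Let $\ell_1:=2$ and $\ell_{k+1}:=\ell_k^{20}$. At {\it scale} $k$ we write $\ell:=\ell_k$, $L:=\ell^{20}$, and
$$F_t:=\{T(L)\le t,\ z_s>-\ell\text{ for all }s\le T(L)\},\qquad p(t):=\sup_{\xi\in\G_M}\P_\xi(F_t).$$
The tagged particle may jump only to the right. This shows that
\begin{equation}\label{e:trivial}
p(t)\ge e^{-2}/L!\quad\text{for }t\ge1,\qquad\P(T(n)\le cn)\ge e^{-Cn}.
\end{equation}
For an admissible law, let $J^-(c)$ and $J^+(c)$ be the lower and upper limits of $-n^{-1}\log\P(T(n)\le cn)$. They are finite and non-increasing in $c$.

\begin{lemma}\label{l:extract}
Fix an admissible law and $c,\eps>0$. There exist $M,K$ such that, at every large enough scale, one can find $q\ge1$ and $t_1,\dots,t_q\in\{1,\dots,KL\}$ with
$$\frac1q\sum_{i=1}^qt_i\le(c+\eps)L,\qquad-\frac1q\sum_{i=1}^q\log p(t_i)\le(J^-(c)+\eps)L .$$
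\end{lemma}

\begin{proof}
Let $d_j:=j-\min\{z_t;\ T(j)\le t<T(j+1)\}$. The leader moves down only when a particle which is alone at that site jumps to the left. So it moves down by single steps, at rate at most $1$. On $\{T(n)\le cn\}$, the sum $\sum_{j<n}d_j$ is therefore bounded by a Poisson variable with mean $cn$.

Fix a small $a>0$. Let $\Omega_n$ be the event that $T(n)\le cn$, that $\sum_{j<n}d_j\le Mn$, and that $\xi_m\in\G_M$ for all but $an$ levels $m<n$. By Proposition~\ref{p:good} and \eqref{e:trivial}, we can fix $M$ so that $\P(\Omega_n)\ge\frac12\P(T(n)\le cn)$ for large $n$.

Say that a level $m\le n-L$ {\it retreats} at scale $k$ if $z_t\le m-\ell$ for some $t\in[T(m),T(m+L)]$. There is then $j\in[m,m+L)$ with $j-m\le d_j-\ell$. So the number of retreating levels is at most
$$\sum_{j<n}\min\big((d_j-\ell_k+1)^+,\ell_{k+1}\big).$$
For each $j$, the sum over $k$ of these terms is at most $3d_j$. Hence, on $\Omega_n$, at most $3M/a$ scales have more than $an$ retreating levels. Let $\Omega_{n,k}$ be the part of $\Omega_n$ on which $k$ is not such a scale. For each $n$,
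\begin{equation}\label{e:scale}
\P(\Omega_{n,k})\ge\tfrac12\P(\Omega_n)
\end{equation}
holds for all but at most $6M/a$ values of $k$. Now restrict $n$ to a sequence which realizes $J^-(c)$. Then all but finitely many $k$ satisfy \eqref{e:scale} for infinitely many $n$ in this sequence. Fix such a $k$, and a large such $n$.

Let $K:=\lceil c/a\rceil$. On $\Omega_n$, at most $an$ levels $m\le n-L$ have $T(m+L)-T(m)>KL$. So on $\Omega_{n,k}$, at least $(1-4a)n$ levels $m\le n-L$ do not retreat and satisfy $\xi_m\in\G_M$ and $T(m+L)-T(m)\le KL$. Some residue class modulo $L$ contains $q\ge(1-4a)n/L$ of them, say $m_1<\dots<m_q$. Put $t_i:=\lceil T(m_i+L)-T(m_i)\rceil$, so that $\sum t_i\le cn+q$.

There are at most $L(KL+1)^{n/L}$ possible lists $(m_i,t_i)_{i\le q}$. By Lemma~\ref{l:poisson}, each occurs with probability at most $\prod p(t_i)$. So one of them satisfies
$$\prod_{i=1}^qp(t_i)\ge\frac{\P(T(n)\le cn)}{4L(KL+1)^{n/L}} .$$
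The lemma follows by taking $a$ small, then $k$ large, then $n$ large.
\end{proof}

\subsection{Repeating blocks}

In the next two lemmas, $M$ and $K$ are fixed, the scale is large, and $1\le t\le KL$.

\begin{lemma}\label{l:finite}
There exists a state $(\zeta,u^*)$ such that $\zeta$ consists of at most $2L^{0.9}$ particles in $[-\ell-1,0]$, $1-u^*(y)\le e^{-y/M}$, and
$$\P_{(\zeta,u^*)}(F_t)\ge e^{-L^{0.92}}p(t).$$
\end{lemma}

\begin{proof}
Take $\xi=(\eta,u^*)\in\G_M$ with $\P_\xi(F_t)\ge p(t)/2$. Call {\it far} the initial $X$ particles which start below $-\ell$. Let $\mathcal T$ be the set of their first hitting times of $-\ell$ that fall in $[0,KL]$. The event $F_t$ is unchanged if each far particle is introduced only at its hitting time. So $\P_\xi(F_t\mid\mathcal T)$ is a function of $\mathcal T$ which does not depend on the initial positions of the far particles.

At most $M(1+L^{0.7})^{5/4}\le L^{0.9}/2$ particles start in $[-L^{0.7},0]$. The others hit $-\ell$ before time $KL$ independently, with probabilities whose sum is at most $\exp(-L^{0.39})$. Hence
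$$\P_\xi(|\mathcal T|>L^{0.9})\le\exp(-L^{0.39}L^{0.9}/2)\le p(t)/4,$$
by \eqref{e:trivial}.

The hitting time of a far particle started at $x$ has, at time $s\le KL$, density at most $P(x+S_s=-\ell-1)$. The sum of these densities is at most $M\,E(2+\ell+|S_s|)^{5/4}\le L$. So, on $\{|\mathcal T|=i\}$, the ordered points of $\mathcal T$ have density at most $L^i$.

Let $\zeta_i$ be obtained from $\eta$ by replacing all the far particles by $i$ particles at $-\ell-1$. The first passage density of $S$ to $1$ is of order $(1+s)^{-3/2}$, hence at least $L^{-2}$ on $[0,KL]$. So, starting from $\zeta_i$, the density of $\mathcal T$ on $\{|\mathcal T|=i\}$ is at least $L^{-2i}$. We obtain
$$p(t)/4\le\sum_{0\le i\le L^{0.9}}L^{3i}\,\P_{(\zeta_i,u^*)}(F_t),$$
and one of the $\zeta_i$ has the required property.
\end{proof}

Let $\theta:=L^{-1/2}$ and $h:=L^{3/4}$. Let $\cS$ be the set of states such that $\sum_x\eta(x)e^{\theta x}\le L^3$ and $1-u(y)\le L^3e^{-\theta y}$ for all $y\ge1$.

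\begin{lemma}\label{l:repeat}
For every $\xi\in\cS$,
$$\P_\xi\big(T(h+L)\le t+1,\ \xi_{h+L}\in\cS\big)\ge e^{-L^{0.97}}p(t).$$
\end{lemma}

\begin{proof}
Declare old all the untagged initial $X$ particles, and consider the core first. Take $(\zeta,u^*)$ from Lemma~\ref{l:finite} and let $\delta:=L^{-4}$. Since $u(h)\ge1/2$, the event of Lemma~\ref{l:reset} has probability at least $\exp(-L^{0.96})$. On this event, Lemma~\ref{l:profile}(i) shows that the profile $u'$ at time $\delta$ satisfies
$$\sum_y(1-u'(y))\le D\delta+2L^3\theta^{-1}e^{-\theta h}\le L^{-2}.$$
Let $V:=\prod_yu'(y)^{N_y}$. Under $\P_{(\zeta,u^*)}$,
$$\E V^{-L^2}\le\exp\Big(\rho\sum_y\big(u'(y)^{-L^2}-1\big)\Big)\le C,$$
so that $V\ge e^{-1}$ except with probability $Ce^{-L^2}$. Let $F'$ be the event that $F_t$ occurs with at most $L^2$ conversions up to time $T(L)$. By Lemma~\ref{l:change}, \eqref{e:count} and \eqref{e:trivial},
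$$\P_{(\zeta,u')}(F')\ge e^{-\rho M-1}\big(\P_{(\zeta,u^*)}(F_t)-Ce^{-L^2}\big)\ge e^{-L^{0.93}}p(t).$$
Suppose that the core realizes the event of Lemma~\ref{l:reset} and then $F'$. It reaches $h+L$ by time $t+1$, with at most $2L^2$ particles of type $X$. Until then, its leader is nonnegative on $[0,\delta]$, and above $h-\ell$ after time $\delta$. Since $\kappa(\theta)(KL+1)$ is bounded, Lemma~\ref{l:profile}(i) also gives $1-u_{h+L}(y)\le L^3e^{-\theta y}$.

The old particles are independent of the core. One started at $x$ reaches $1$ before time $\delta$ with probability at most $\delta^{|x|+1}\le\delta e^{\theta x}$, and these probabilities sum to at most $1/L$. Moreover, the sum of $e^{\theta x}$ over the positions of the old particles is a submartingale. It exceeds $L^4$ before time $KL+1$ with probability at most $C/L$. If neither event occurs, the old particles stay below $4\theta^{-1}\log L\le h-\ell$ and do not disturb the core. They then add at most $L^4e^{-\theta L}\le1$ to $\sum_x\eta_{h+L}(x)e^{\theta x}$.
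\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:J}]
Consider two admissible laws, with functions $J^\pm$ and $\tilde J^\pm$. Let $c_1,c_2,\eps>0$. Apply Lemma~\ref{l:extract} to the first law, for $c_1$ and for $c_2$, with common values of $M,K$ and a common large scale. Concatenate copies of the two lists so that each gets half of the entries, and repeat the result periodically.

Under the second law, the initial state is in $\cS$ with probability at least $1/2$ if the scale is large. Apply Lemmas~\ref{l:repeat} and~\ref{l:poisson} along the first $\lceil n/L\rceil$ entries of the periodic list. This gives
\begin{equation}\label{e:mid}
\tilde J^+\Big(\frac{c_1+c_2}2+2\eps\Big)\le\frac{J^-(c_1)+J^-(c_2)}2+2\eps .
\end{equation}
Taking $c_1=c_2=c$, we get $\tilde J^+(c')\le J^-(c)$ for all $c'>c$. As the two laws are arbitrary, all the functions $J^\pm$ have the same right limits, which we denote by $J$. By \eqref{e:mid}, the monotone function $J$ is midpoint convex. So it is convex and continuous, and $J^-=J^+=J$.
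\end{proof}

\section{Speedup probabilities}\label{s:up}

This section proves Proposition~\ref{p:up}. We use the following estimate, proved in the appendix. It is close to the linear growth theorem of \cite{DS}, but we need it from every state in $\G$.

\begin{prop}\label{p:ball}
Let $\xi\in\G$. Under $\P_\xi$, the sequence $(T(n)/n)_{n\ge1}$ is tight, and a.s. $z_t\ge t^{4/5}$ for all large $t$.
\end{prop}

\subsection{A zero-one law}

Let $Z:=\limsup_nT(n)/n$.

\begin{lemma}\label{l:01}
There exists $c_*\in(0,+\infty]$ such that $\P_\xi(Z=c_*)=1$ for all $\xi\in\G$.
\end{lemma}

\begin{proof}
Assume that $\P_\xi(Z>c)>0$ for some $c$ and some $\xi=(\eta,u)\in\G$. We show that $Z>c$ a.s. from every state in $\G$. Together with \eqref{e:linear}, this proves the lemma.

Let $\psi(t):=((t-1)^+)^{4/5}$. Apply the exponential martingale on dyadic time intervals. This shows that $\sup_t(S_t-\psi(t))$ has moments of all orders. It also vanishes with positive probability. Hence, for $x\le0$,
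\begin{equation}\label{e:barrier}
P\big(x+S_t\le\psi(t)\text{ for all }t\big)\ge e^{-Cw(x)} .
\end{equation}

{\it Step 1: reduction to finitely many $X$ particles.} By Proposition~\ref{p:ball}, there is an integer $h\ge1$ such that
$$F:=\{Z>c,\ z_t\ge t^{4/5}-h\text{ for all }t\}$$
has positive probability under $\P_\xi$. By the Borel--Cantelli lemma, only finitely many initial $X$ particles ever reach the curve $t^{4/5}-h$. So for some $\ell$, with positive probability, $F$ occurs and the particles started below $-\ell$ stay strictly below the leader. Removing them, we find a finite configuration $\zeta$ with $\P_{(\zeta,u)}(F)>0$.

{\it Step 2: a uniform lower bound.} Start from any state in $\G_M$, and declare old the untagged initial $X$ particles. Apply Lemma~\ref{l:reset} to the core, with $\zeta$, $h$ and $\delta=1$. The resulting event has probability bounded below, uniformly on $\G_M$. On it, by Lemma~\ref{l:profile}(i), the profile $u'$ at time $1$ satisfies $u'\ge u^0$. Here $u^0$ depends only on $M$ and $D$, is positive, and has $\sum_y(1-u^0(y))<+\infty$. Lemma~\ref{l:change} gives
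$$\P_{(\zeta,u')}(F)\ge e^{-\rho\sum_y(1-u(y))}\,\E_{(\zeta,u)}\Big[\un_F\prod_yu^0(y)^{N_y}\Big]>0 .$$
If $F$ occurs after time $1$, the core satisfies $Z>c$ and its leader stays at or above $\psi$. By \eqref{e:barrier}, the old particles stay at or below $\psi$ with probability at least $e^{-CM}$, independently of the core. Thus $\inf_{\xi'\in\G_M}\P_{\xi'}(Z>c)>0$ for every $M$.

{\it Step 3: conclusion.} Start from any state in $\G$. By Propositions~\ref{p:ball} and~\ref{p:good}, there is a.s. some $M$ such that $\xi_m\in\G_M$ for infinitely many $m$. By Step 2, the martingale $\P(Z>c\mid\F_m)=\P_{\xi_m}(Z>c)$ then does not tend to $0$. Since it tends to $\un_{\{Z>c\}}$, we have $Z>c$ a.s.
\end{proof}

\subsection{Proof of Proposition~\ref{p:up}}

Fix $0<c<c'<c_*$ and let $\eps:=(1-c/c')/4$. For an integer $L\ge1$, put
$$A_L:=\{T(k)>c'k\text{ for some }1\le k\le L\}.$$
By Lemma~\ref{l:01}, $\P_\xi(A_L)$ increases to $1$ with $L$ for each $\xi\in\G$.

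The set $\G_M$ is compact for the topology of pointwise convergence, and $\xi\mapsto\P_\xi(A_L)$ is continuous on it. Indeed, $A_L$ depends only on the leader up to time $c'L$. Profiles which converge in $\G_M$ converge in $\ell^1$, so the laws of $\Pi$ converge in total variation. Finally, the probability that a particle started below $-\ell$ meets the tagged one before time $c'L$ tends to $0$ as $\ell\to+\infty$, uniformly on $\G_M$.

Fix an admissible law, and take $M$ from Proposition~\ref{p:good} with $A=1$. By Dini's theorem, we can choose $L$ so that $\P_\xi(A_L)\ge1-\eps$ on $\G_M$. Call the level $m$ {\it fast} if $T(m+k)-T(m)\le c'k$ for all $1\le k\le L$. The event $\{\xi_m\in\G_M,\ m\text{ is fast}\}$ belongs to $\F_{m+L}$, and has probability at most $\eps$ given $\F_m$. Apply Azuma's inequality in each residue class modulo $L$. It shows that at most $2\eps n$ of these events occur for $m<n$, except with exponentially small probability. So, outside an event of exponentially small probability, $T(n)\le cn$ implies that at most $3\eps n$ levels $m<n$ are fast.

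Now walk along the levels, starting from $0$. From a fast level, go to the next one. From any other level $m$, go to a level $m+k$ with $k\le L$ and $T(m+k)-T(m)>c'k$. Stop on passing $n-L$. With at most $3\eps n$ fast levels, we get
$$T(n)\ge c'(n-L-3\eps n)>cn$$
for large $n$. Hence $\P(T(n)\le cn)$ is exponentially small for every $c<c_*$.

By the Borel--Cantelli lemma, $\liminf T(n)/n\ge c_*$ a.s. So $T(n)/n\to c_*$ by Lemma~\ref{l:01}. Tightness forces $c_*<+\infty$, and we put $v:=1/c_*$. \qed

\section{Slowdown large deviations}\label{s:down}

As in \cite{BR10}, the front can be stopped by acting only on the particles near a given site. Since the $Y$ particles move, we keep them all out of a strip.

\begin{proof}[Proof of Proposition~\ref{p:down}]
Let $m:=\lceil bt\rceil$. Let $\Pi'$ be the set of points of $\Pi$ whose path $\omega$ visits the strip $[b't-t^{2/3},b't]$ before time $t$. Consider the process built from $\Pi\setminus\Pi'$, which is independent of $\Pi'$. We claim that its front lies in $[bt,b't]$ at time $t$, with probability tending to $1$.

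With probability tending to $1$, no path of $\Pi'$ visits $(-\infty,m]$ before time $t$. The two processes then agree up to time $\min(T(m),t)$. Since $\P(T(m)\le t)\to1$, this gives the lower bound on the front.

Also, with probability tending to $1$, no initial $X$ particle reaches $b't$ before time $t$, and every point of $\Pi$ with $\omega_0\le b't$ has $\max_{s\le t}S_s<t^{2/3}$. In the process without $\Pi'$, a first $X$ particle to exceed $b't$ before time $t$ would then have been converted to the left of the strip, and would have crossed it. This is impossible, and the claim follows.

The mean of $|\Pi'|$ is at most $\rho(t^{2/3}+1+2\sqrt{8Dt})$. It remains to ask that $\Pi'$ be empty.
\end{proof}

\section{The speed at high density}\label{s:speed}

In this section we start from a single $X$ particle, with $u\equiv1$, and $\rho$ is large. Let $\tau_m:=\rho\Delta_m$. For a sequence $(U_m)$ of random variables we write $\langle U\rangle:=n^{-1}\sum_{0\le m<n}\E U_m$. Statements about such averages hold for $n$ large, all other parameters being fixed. By Proposition~\ref{p:up} and Fatou's lemma, for every $K$,
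\begin{equation}\label{e:fatou}
\limsup_n\langle\min(\tau,K)\rangle\le\rho/v\le\liminf_n\langle\tau\rangle .
\end{equation}

For $0\le s<\tau_m$, let $\rho\,x_m(s)$ be the number of conversions during $[T(m),T(m)+s/\rho]$. Let $O_m$ be the number of particles which were of type $X$ before $T(m)$ and visit $m$ before $T(m+1)$, with $O_0:=1$. Let $\mathcal E_m$ be the total time spent at $m$ by $X$ particles before $T(m+1)$. Each of them jumps to the right at rate $1$, so $\mathcal E_m$ is exponential with mean $1$. Moreover,
\begin{equation}\label{e:hazard}
\mathcal E_m\le\int_0^{\tau_m}\big(x_m(s)+O_m/\rho\big)\,ds .
\end{equation}

\begin{lemma}\label{l:old}
If $v\ge\rho/2$, then $\langle\un_{\{O>\rho^{3/4}\}}\rangle\le C\rho^{-1/4}$, where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
With probability tending to $1$, $T(n)\le3n/\rho$. By \eqref{e:riesz}, the level $m+1$ is then $\rho^{-1/2}$-regular for all but $3n\rho^{-1/2}$ values of $m<n$. Take such an $m\ge1$, and a particle counted in $O_m$ which became of type $X$ while the front was at $m-k$, $k\ge1$. Its walk $S$ makes at least $k$ jumps to the right before time $2k\rho^{-1/2}$. For a given walk, this has probability at most $(2e\rho^{-1/2})^k$. Sum over $k$, over $\Pi_{n,3n/\rho}$ and over the initial particle. By \eqref{e:count}, the sum of these $O_m$ has mean at most $C\rho^{1/2}n$. Markov's inequality concludes.
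\end{proof}

\subsection{Proof of Theorem~\ref{t:speed} (a)}

We use $f_j$, $B^m_j$, $Q_m$, $\Gamma_j$ and $j_0$ from the appendix. Here $j_0$ depends only on $D$. Suppose that no $B^m_i$ with $i\ge j$ occurs. In \eqref{e:profile}, let $W$ stay put for a time $T(m)-T(m-2^j)$, and then realize $\Gamma_j$. If $T(m)-s\in[T(m-2^{i+1}),T(m-2^i))$ with $i\ge j$, then $s\le f_{i+1}$ and $z_{T(m)-s}<m-2^i$. So the constraint in \eqref{e:profile} holds with $y=0$, and
\begin{equation}\label{e:u0}
u_m(0)\ge P(\Gamma_j)\,e^{-2D(T(m)-T(m-2^j))}.
\end{equation}
By Lemma~\ref{l:poisson}, looking at the first jumps of the particles converted at time $T(m)$,
\begin{equation}\label{e:tau}
\P(\tau_m>s\mid\F_m^-)\le\exp\big(-u_m(0)\,\rho\,(1-e^{-2s/\rho})/2\big).
\end{equation}

By Lemma~\ref{l:slow} and \eqref{e:u0} with $j=j_0$, $u_m(0)$ is bounded below by a positive constant on $Q_m$, outside an event of probability $Ce^{-\rho}$. On this part of $Q_m$, the right side of \eqref{e:tau} is at most $e^{-s/C}$ for $s\le\rho f_{j_0}$. Lemma~\ref{l:slow} also shows that $\E[(\tau_m-\rho f_{j_0})^+;Q_{m+1}]\to0$ as $\rho\to+\infty$, uniformly in $m$.

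Now let $m\to+\infty$ and then $\rho\to+\infty$. Since $\P(Q_m)\to1$, the variables $\tau_m$ are tight in this limit. So $T(m)-T(m-2^j)\to0$ in probability for each $j$, and $u_m(0)\to1$ in probability by \eqref{e:u0}. By \eqref{e:tau} and dominated convergence, the upper limit of $\E[\tau_m;Q_m\cap Q_{m+1}]$ is at most $1$. As $Q_m$ holds a.s. for all large $m$, Fatou's lemma gives $\limsup_\rho\rho/v\le1$.

Conversely, fix $K,\eps>0$. By Lemma~\ref{l:poisson} and \eqref{e:count}, for $s<\min(\tau_m,K)$ the number $\rho x_m(s)$ is bounded by a Poisson variable with mean $\rho+DK$. By \eqref{e:hazard} and Lemma~\ref{l:old}, we therefore have $\min(\tau_m,K)\ge\min(\mathcal E_m/(1+\eps),K)$, outside events whose average probability vanishes as $\rho\to+\infty$. Now \eqref{e:fatou} gives $\liminf_\rho\rho/v\ge1$. \qed

\subsection{Proof of Theorem~\ref{t:speed} (b)}

Fix an integer $k_0\ge1$. With $\tau_i:=0$ for $i<0$, let
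$$\lambda_m:=\max\Big(1,\ \sup_{k\ge k_0}\frac1k\sum_{i=m-k}^{m-1}\tau_i\Big).$$
Then $z_{T(m)-s}\le m+k_0-\rho s/\lambda$ for every $\lambda\ge\lambda_m$. By Lemma~\ref{l:profile}(ii),
$$u_m(y)\ge u^\lambda(y):=\big(1-e^{-\theta(y-k_0)}\big)^+,\qquad\text{where }\theta>0\text{ solves }D\kappa(\theta)=\theta\rho/\lambda .$$
So, seen from $m$ at time $T(m)$, the $Y$ particles contain a Poisson field with profile $u^\lambda$. Put $\phi:=\rho^2/\lambda$. As $D\to+\infty$, we have $\rho\theta D/\phi\to1$, uniformly in $\lambda\ge1$. We use two facts about this field, valid for $D$ large depending on $\rho$ and $k_0$.

\begin{itemize}
\item[(F1)] Fix $d\ge0$. The mean number of paths which first hit $0$ during $[t_1,t_2]$, and reach $-d$ by time $t_2$, is $\phi\,(t_2-t_1+o(1))$ as $D\to+\infty$. This is uniform in $\lambda\ge1$ and $0\le t_1<t_2\le1$.
\item[(F2)] For $t\ge1$ and $0\le d\le t$, the mean number of paths which reach $-d$ by time $t$ is at least $C^{-1}\min(\phi t,\sqrt t)\,e^{-Cd^2/(Dt)}$, with $C$ absolute.
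\end{itemize}

For (F1), note that $u^\lambda(y)\le\theta y$, with asymptotic equality for $y$ of order $\sqrt D$. Then use the invariance principle, together with the identity $\int_0^\infty y\,P(\max_{s\le t}B_s\ge y)\,dy=t$ for a Brownian motion $B$ of variance $2$. For (F2), keep only the paths which start in $[\sqrt{Dt},2\sqrt{Dt}]$.

\subsubsection*{Step 1: one level}

We claim that for each $p\ge2$ there is $C_p$, depending only on $p$, such that for $D$ large
\begin{equation}\label{e:moment}
\E[\tau_m^p\mid\F_m]^{1/p}\le C_p\max\big(\sqrt{\lambda_m},\lambda_m/\rho\big).
\end{equation}
Shift $m$ and $T(m)$ to the origin, and tag the particle which has just arrived. Take $\lambda=\lambda_m$ and $\sigma:=\max(\phi^{-1/2},\phi^{-1})$. It suffices to show that $\P(\Delta_m>x\sigma\mid\F_m)\le2x^{-q}$ for each integer $q$ and all $x\ge x_0(q)$.

Suppose first that $x\le\phi^2$. Let $d:=8q$ and $t:=x^{1/8}\phi^{-1/2}$, so that $1/\rho\le t\le\min(x^{-1/8},x\sigma)$. The tagged particle goes below $-d$ before time $t$ with probability at most $t^{d+1}\le x^{-q}$. Cut $[0,t]$ into $2(d+1)$ windows of length $\delta$. For each odd window, look for a point $(\omega,S)$ with two properties. First, $\omega$ hits $0$ for the first time, and reaches $-d$, within this window. Second, $S$ makes a single jump during $[0,1]$, to the right and before time $\delta$. By (F1), the mean number of such points is at least $\phi\delta^2/(2e^2)$, and $\phi\delta^2=x^{1/4}/(2d+2)^2$.

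Suppose that every odd window has such a point, that the tagged particle stays at or above $-d$, and that $\Delta_m>t$. Then each of these points is converted within its window. By induction, the leader is at least $-d+i$ from the end of window $2i$ on. For $i=d+1$ this is a contradiction, which proves the bound in this case.

Suppose now that $x>\phi^2$. Let $t:=x^{1/2}\sigma$, so that $t\ge x^{1/4}$ and $\phi t\ge x^{1/2}$. Let $d:=\lceil\sqrt{8qt\log x}\,\rceil$. Again the tagged particle goes below $-d$ before time $t$ with probability at most $x^{-q}$. If it does not, then $\Delta_m\le x\sigma$ as soon as there is a point $(\omega,S)$ such that $\omega$ reaches $-d$ by time $t$ and $S_{x\sigma/2}>d$. By (F2), for $D$ large, the mean number of such points is at least $x^{1/16}/C$. This proves \eqref{e:moment}.

Next, let $a>0$. We claim that, for $\rho$ large and then $D$ large,
\begin{equation}\label{e:mean}
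\E[\tau_m\mid\F_m]\le g_m:=\sqrt{\pi\lambda_m/2}+a\lambda_m .
\end{equation}
When $\lambda_m$ exceeds a constant depending on $a$, this follows from \eqref{e:moment}. Otherwise, fix $s>0$. With probability tending to $1$, the tagged particle does not move before time $s/\rho$. In that case $\tau_m\le s$ as soon as there is a point $(\omega,S)$ such that $\omega$ hits $0$ at a time $t$, and the first jump of $S$ is to the right and occurs before $s/\rho-t$. By (F1), the mean number of such points is asymptotically $\phi(s/\rho)^2/2=s^2/(2\lambda_m)$. So $\P(\tau_m>s\mid\F_m)\le e^{-s^2/(2\lambda_m)}+o(1)$. Integrating with the help of \eqref{e:moment} gives \eqref{e:mean}.

\subsubsection*{Step 2: lower bound on the speed}

Write $\|U\|_p:=\langle|U|^p\rangle^{1/p}$ and $\Lambda:=\|\lambda\|_p$, which is finite by \eqref{e:moment} and induction on $m$. Let $e_i:=\tau_i-\E[\tau_i\mid\F_i]$, and let $e_i=g_i=0$ for $i<0$. Since $g_{m-1}\ge1$, we have for $m\ge1$
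$$\lambda_m\le\sup_{k\ge1}\frac1k\sum_{i=m-k}^{m-1}g_i+\sup_{k\ge k_0}\frac1k\Big|\sum_{i=m-k}^{m-1}e_i\Big| .$$
By the one-sided maximal inequality of Hardy and Littlewood \cite{HL}, the first term has norm at most $\frac p{p-1}\|g\|_p$. By the inequalities of Doob and Burkholder, $\max_{k\le N}|\sum_{i=m-k}^{m-1}e_i|$ has norm at most $C_p\sqrt N\|e\|_p$. Summing over dyadic ranges of $k$ and using \eqref{e:moment}, we see that the second term has norm at most $C_pk_0^{-1/2}\Lambda$. Hence
$$\Lambda\le\frac p{p-1}\Big(\sqrt{\pi\Lambda/2}+a\Lambda\Big)+C_pk_0^{-1/2}\Lambda+n^{-1/p}.$$

Let $\eps>0$ be small, and put $\bar\lambda:=\pi/2+2\eps$. Choose $p$ large, then $k_0$ large and $a$ small, then $\rho$, $D$ and $n$ large, in this order. We get $\Lambda\le\pi/2+\eps$. By \eqref{e:mean} and Markov's inequality, it follows that
\begin{equation}\label{e:lam}
\langle\tau\rangle\le\bar\lambda,\qquad\langle\un_{\{\lambda>\bar\lambda\}}\rangle\le(\Lambda/\bar\lambda)^p\le\eps .
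\end{equation}
By \eqref{e:fatou}, $\rho/v\le\pi/2+2\eps$. In particular, Lemma~\ref{l:old} applies.

\subsubsection*{Step 3: upper bound on the speed}

The stream of $Y$ particles found in Step 2 already accounts for almost all conversions, so that nothing is left to make the front faster. To make this precise, let $N_m:=x_m(\tau_m-)$. Let $\Omega_m$ be the event that $T(n)\le3n/\rho$, $\tau_m\le1/\eps$, $O_m\le\eps\rho$, and
\begin{equation}\label{e:incr}
N_m-x_m(s)\ge(\tau_m-s)/\bar\lambda-\eps\qquad\text{for }0\le s<\tau_m .
\end{equation}

Suppose that $\lambda_m\le\bar\lambda$. Count the paths of the field with profile $u^{\bar\lambda}$ which hit $m$ by time $T(m)+s/\rho$. By (F1) and the law of large numbers for Poisson processes, with probability tending to $1$ this number is within $\eps\rho/2$ of $\rho s/\bar\lambda$ for all $s\le1/\eps$. As long as the particle which first reached $m$ has not moved, and before $T(m+1)$, these paths are converted when they hit $m$. With \eqref{e:lam} and Lemma~\ref{l:old}, this shows that $\langle\un_{\Omega^c}\rangle\le C\eps$.

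On $\Omega_m$, \eqref{e:hazard} and \eqref{e:incr} give $\mathcal E_m\le(N_m+2\eps)\tau_m-\tau_m^2/(2\bar\lambda)$. With $\tau^0_m:=\sqrt{2\bar\lambda\mathcal E_m}$, this reads
$$N_m+2\eps\ge\frac{\tau_m^0}{\bar\lambda}+\frac{(\tau_m^0-\tau_m)^2}{2\bar\lambda\tau_m}.$$
By \eqref{e:count}, $\langle N\un_\Omega\rangle\le1+\eps$. Also $\E\tau^0_m=\sqrt{\pi\bar\lambda/2}\ge\pi/2$, so that $\langle\tau^0\un_\Omega\rangle\ge\pi/2-C\sqrt\eps$. Therefore
$$\big\langle\un_\Omega\,(\tau^0-\tau)^2/\tau\big\rangle\le C\sqrt\eps .$$
By Schwarz's inequality and \eqref{e:lam}, $\langle|\tau^0-\tau|\un_\Omega\rangle\le C\eps^{1/4}$. Finally, \eqref{e:fatou} with $K=1/\eps$ gives $\rho/v\ge\pi/2-C\eps^{1/4}$. The constants in this step are absolute, so the proof is complete. \qed

\section{Appendix: estimates on hitting times}

We use the standard bound $P(S_s\ge k)\ge C^{-1}e^{-Ck^2/s}$, valid for $1\le\sqrt s\le k\le s$.

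\begin{lemma}\label{l:relay}
There exists $c_0=c_0(D)>0$ such that, if $\ell\ge8$ and $u\ge1/2$ on $[\ell/4,\ell/2]$, then for all $k\ge1$ and $s>0$,
$$\P_{(\eta,u)}\big(T(\ell)\le\ell^2,\ T(k)>T(\ell)+s\big)\le\exp\big(-c_0\,\rho\,\ell\,P(S_s\ge k)\big).$$
\end{lemma}

\begin{proof}
Consider the points $(\omega,S)$ such that $\omega_0\in[\ell/4,\ell/2]$, $\max_{t\le\ell^2}|\omega_t-\omega_0|\le\ell/4$ and $S_s\ge k$. Their mean number is at least $c_0\rho\ell P(S_s\ge k)$. If $T(\ell)\le\ell^2$, such a point is converted by time $T(\ell)$, at a nonnegative site. Then $T(k)\le T(\ell)+s$.
\end{proof}

For $j\ge1$ let $f_j:=4^j/\sqrt j$, and define
\begin{gather*}
B_j^n:=\{T(n)-T(n-2^j)>f_j\},\qquad Q_n:=\bigcap_{j:\,2^{j+1}>n}(B_j^n)^c,\\
\Gamma_j:=\Big\{\max_{s\le f_{i+1}}|W_s|\le2^{i-4}\text{ for all }i\ge j\Big\}.
\end{gather*}
The $i$-th condition in $\Gamma_j$ fails with probability at most $2e^{-\sqrt i/C}$, with $C$ depending on $D$. So $P(\Gamma_j)\to1$.

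\begin{lemma}\label{l:slow}
Let $\xi\in\G_M$. There exists $j_0$, depending only on $D$ and $M$, such that $P(\Gamma_{j_0})\ge3/4$ and, for all $j\ge j_0$ and $n\ge1$,
\begin{equation}\label{e:slow}
\P_\xi\Big(Q_n\cap\bigcup_{i\ge j}B_i^n\Big)\le\sum_{i\ge j}\exp(-\rho\,2^{i/2}).
\end{equation}
Moreover, $\P_\xi$-a.s., $Q_n$ holds for all large $n$.
\end{lemma}

\begin{proof}
We look at the largest scale on which the front is slow. It suffices to bound by $\exp(-\rho2^{j/2})$ the probability that $B^n_j$ occurs and no $B^n_i$ with $i>j$ does, for $j$ large with $2^{j+1}\le n$. Let $\ell:=2^j$ and $m:=n-2\ell$. This event implies
\begin{equation}\label{e:back}
T(m)-T(n-2^i)\le f_i\qquad\text{for all }i>j,
\end{equation}
which is an event in $\F_m$. It also implies
\begin{equation}\label{e:forw}
T(m+\ell)-T(m)\le f_{j+1}\le\ell^2,\qquad T(m+2\ell)>T(m+\ell)+f_j .
\end{equation}

Assume \eqref{e:back}, and let $s\le T(m)$. We always have $z_{T(m)-s}\le m$. If $f_i<s\le f_{i+1}$ with $i\ge j+2$, we have $z_{T(m)-s}<n-2^i\le m-2^{i-1}$. So on $\Gamma_{j+1}$, for $y\ge\ell/4$, the walk $m+y+W_s$ stays at least $\ell/8$ above $z_{T(m)-s}$. By \eqref{e:profile},
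$$u_m(y)\ge P(\Gamma_{j+1})\big(1-e^{-\ell/(8M)}\big)\ge1/2 .$$
By Lemmas~\ref{l:poisson} and~\ref{l:relay}, the conditional probability of \eqref{e:forw} is then at most $\exp(-c_0\rho\,2^jC^{-1}e^{-C\sqrt j})$. This proves \eqref{e:slow}.

For the last claim, apply Lemma~\ref{l:relay} with $s=\ell^2$ and $k=k(\ell):=\lceil\ell(\log\ell)^{2/5}\rceil$. The bound is summable in $\ell$. So a.s., for all large $\ell$,
$$T(\ell)\le\ell^2\quad\text{implies}\quad T(2\ell)\le T(k(\ell))\le2\ell^2 .$$
The tagged particle alone ensures that $T(\ell)\le\ell^2$ for infinitely many $\ell$. Starting from a large such $\ell$, we get $T(k(2^i\ell))\le2(2^i\ell)^2$ for all $i\ge0$. Hence $T(n)=O(n^2(\log n)^{-4/5})$. For large $n$, this is smaller than every $f_j$ with $2^{j+1}>n$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:ball}]
If $\Delta_{n-1}>f_j$, then $B_j^n$ occurs. By \eqref{e:slow}, each moment of $\Delta_{n-1}\un_{Q_n}$ is therefore bounded uniformly in $n$. Since $Q_n$ holds a.s. for all large $n$, the sequence $T(n)/n$ is tight.

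The Borel--Cantelli lemma also shows that a.s. $\Delta_n\le n^{1/10}$ for large $n$. So $r_t\ge t^{9/10}$ for large $t$. By the same lemma, for large $n$, the particle which first reaches $n$ stays above $n/2$ during the next $n^{1/10}$ units of time. Thus $z_t\ge r_t/2\ge t^{4/5}$ for large $t$.
\end{proof}

\end{document}
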